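# A proof of the generalized Wright conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liz, Pinto, Robledo, Trofimchuk and Tkachenko conjectured that local stability implies global stability for $x'(t)=f(x(t-1))$ when $f$ is a monotone or unimodal negative feedback with negative Schwarzian derivative. We prove this, including the critical case $f'(0)=-\pi/2$. In particular we obtain a proof of Wright's conjecture that needs no computer. We also show that the companion conjecture of Liz, Tkachenko and Trofimchuk, for equations with a damping term, is false.

## 1. Introduction

Consider
$$x'(t)=f(x(t-1)).\tag{1}$$
Write $Sf=f'''/f'-\frac32(f''/f')^2$ for the Schwarzian derivative. The following hypothesis was introduced in [11].

**(H)** $f\in C^3(\mathbb R)$, $xf(x)<0$ for $x\ne0$, and $f'(0)<0$. The function $f$ is bounded below and has at most one critical point $x^*$, which is a local extremum. Finally, $Sf(x)<0$ for $x\neq x^*$.

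The *generalized Wright conjecture* [11, Conjecture 1.2] states that, under (H), every solution of (1) tends to $0$ if $-f'(0)<\pi/2$. The formulation in [6] includes the value $\pi/2$. The case $f(x)=\alpha(e^{-x}-1)$ is Wright's conjecture of 1955 [16].

### Previous results

* For Wright's nonlinearity, Wright [16] treated $\alpha\le3/2$. Bánhelyi, Csendes, Krisztin and Neumaier [2] reached $1.5706$, and van den Berg and Jaquette [4] reached $\pi/2$. The last two proofs are computer-assisted and specific to this nonlinearity.
* For the whole class (H), the best bound was $-f'(0)\le 3/2$ [11].
* For decreasing $f$ satisfying (H), Díaz, Hasík, Kopfová and Trofimchuk [6] reached $37/24$ in 2025, using interval arithmetic.
* The sharp constant was known for decreasing $f$ with $f''(0)=0$ [6], and for a class of odd $f$ [10]. Balázs and Röst [1] showed that (H) excludes a subcritical Hopf bifurcation.

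### New results

**Theorem 1.** *Assume (H). The zero solution of (1) is globally asymptotically stable if and only if $-f'(0)\le\pi/2$.*

Necessity is the classical linear instability. Sufficiency holds under the following weaker hypothesis, which allows any number of critical points.

**(M)** $f\in C^1(\mathbb R)$, $xf(x)<0$ for $x\neq0$, and $\tau:=-f'(0)>0$. With $g=-f/\tau$, there is $b\in\mathbb R$ such that $1-bg>0$ and, for $\psi=g/(1-bg)$, the ratio $\psi(x)/x$ is nonincreasing in $|x|$ on each half-line. If $b=0$, we also require that $g$ is bounded above or below and that $|g(x)|<|x|$ for $x\ne0$.

**Theorem 2.** *If (M) holds and $\tau\le\pi/2$, then the zero solution of (1) is globally asymptotically stable.*

Theorem 1 gives exact thresholds for the two population models reduced to (H) in [11].

* For the food-limited model $N'=rN\frac{1-N(t-h)}{1+cN(t-h)}$, with $r>0$ and $c\ge0$, the equilibrium $1$ is globally asymptotically stable among positive solutions exactly when $rh\le\frac\pi2(1+c)$.
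* For the Allee model $N'=N\,(c_0+c_1N(t-h)-c_2N(t-h)^2)$, with $c_0,c_2>0$ and positive equilibrium $N_*$, the exact condition is $hN_*(2c_2N_*-c_1)\le\pi/2$.

Liz, Tkachenko and Trofimchuk [12, Conjecture 2.1] conjectured that local asymptotic stability also implies global attractivity for
$$x'(t)=-\delta x(t)+f(x(t-h)),\qquad\delta>0,\tag{2}$$
under (H), even with $Sf\le0$. Jiménez López and Parreño [8] disproved a discrete analogue by finding a subcritical bifurcation. The same strategy works here.

**Theorem 3.** *Let $\delta=\sqrt3$ and $h=5\pi/6$. There is a bounded real-analytic $f$ satisfying (H), with $f'<0$, such that the zero solution of (2) is exponentially stable and (2) has a nonconstant periodic solution.*

Theorem 3 does not decide Smith's conjecture on Nicholson's equation, which concerns one particular family of nonlinearities (see [12]).

### Method

Our argument resembles the idea behind the Morse decomposition of Bartha, Garab and Krisztin [3], which goes back to Myshkis, Mallet-Paret [13], and Mallet-Paret and Sell [14]. One counts sign changes of bounded entire solutions, without assuming monotone feedback. The count can change only at a multiple zero, and a multiple zero is analysed by stepping back one delay.

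We count the sign changes of $x-y$ instead of those of $x$. Here $y$ is a periodic solution of a *different* equation, with Möbius feedback and a longer delay. Section 3 shows that no double zero can appear as $y$ is deformed. Section 4 constructs a continuum of such $y$ that shrinks to zero, and this forces $x=0$.

The phase-plane form of the count is in the tradition of Kaplan and Yorke [9] and Walther [15]. Comparison of $f$ with a Möbius function comes from [11]. The only numerical input is a short list of inequalities between explicit constants.

## 2. Reductions and an a priori bound

### (H) implies (M)

Put $b=-g''(0)/2$. Let $I$ be the largest open interval containing $0$ on which $g'>0$ and $bg<1$. On $I$ we have $S\psi=Sg<0$, and $\psi'(0)=1$, $\psi''(0)=0$. The function $u=(\psi')^{-1/2}$ satisfies $u''=-\frac12u\,S\psi>0$ and $u'(0)=0$. Hence $\psi'$, and therefore $\psi(x)/x$, is strictly decreasing in $|x|$ on each side of $0$ in $I$.

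In particular $|\psi(x)|\le|x|$ on $I$, so $1-bg=1/(1+b\psi)$ cannot vanish at a finite endpoint of $I$. Such an endpoint must therefore be $x^*$. Beyond $x^*$, the function $g$ keeps its sign and $|g|$ decreases. There $1-bg>0$ and $|\psi|$ decreases. This proves (M), so Theorem 1 follows from Theorem 2.

### Normalization

From now on assume (M) and $\tau\le\pi/2$. Rescale time and, if $b\ne0$, replace $x$ by $bx$. Then $b\in\{0,1\}$, and (1) becomes
$$x'(t)=-g(x(t-\tau)),\qquad g=G\circ\psi,\qquad G(s)=\frac{s}{1+bs}.\tag{3}$$
Here $1+b\psi>0$, and
$$0<\frac{\psi(s)}s\le1,\qquad \psi'(s)\le\frac{\psi(s)}{s}\qquad(s\ne0).\tag{4}$$

### Entire solutions

The function $g$ is bounded on one side, say $g\le C$. (If $b=1$, then $g<1$.) A solution increases once it has been negative for time $\tau$, and it can fall by at most $C\tau$ in time $\tau$. So it is bounded below. Then $x'$ is bounded above, and the same argument bounds $x$ above.

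It therefore suffices to show that **every bounded entire solution of (3) is zero**. Attractivity then follows because $\omega$-limit sets consist of segments of such solutions. For stability, suppose that solutions with initial data tending to $0$ first reach $|x|=\epsilon$ at times $t_n$. Then $t_n\to\infty$, and a subsequence of their translates by $t_n$ converges to a nonzero bounded solution on $(-\infty,0]$. This extends to a bounded entire solution, a contradiction.

Suppose, then, that a nonzero bounded entire solution exists. Let $\mathcal X$ be the closure of its translates in $C^1_{\rm loc}(\mathbb R)$. This is a compact, translation-invariant set of entire solutions. Put
$$K=\{(x(0),x'(0)):x\in\mathcal X\},\qquad M=\max_{\mathcal X}x(0),\qquad -m=\min_{\mathcal X}x(0).$$
A bounded entire solution of one sign is monotone, and both its limits are zeros of $g$, so it vanishes. Hence $m,M>0$.

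The next estimate uses Wright's method, as in [11].

**Lemma 4.** *If $b=1$, then $M<0.64$, $m<1$, and $W:=m/(1-m)<0.53$.*

*Proof.* Put $T=\pi/2$. Differentiation shows that for $z\geq 0$,
$$\frac{z(6+3z)}{6+6z+z^2}\le\ln(1+z)\le\frac{z(6+z)}{6+4z}.\tag{5}$$

Let $V=G(M)<1$ and $z=TV$. By (4), $x'\ge-V$ for all $x\in\mathcal X$. Choose $x\in\mathcal X$ with $x(\tau)=-m$. Then $x'(\tau)=0$, so $x(0)=0$ and $x(-t)\le Vt$ for $t\ge0$. Thus
$$m=\int_0^\tau g(x(-t))\,dt\le\int_0^TG(Vt)\,dt=T\Big(1-\frac{\ln(1+z)}z\Big).$$
By (5),
$$\frac1m\ge\frac2{T^2}\Big(1+\frac1M\Big)+\frac1T\Big(1+\frac1{3+z}\Big).\tag{6}$$
Since $z<2$, this gives $m<1$ and $1/W\ge0.8105/M+c$ with $c=0.574$.

Now $x'\le W$ for all $x\in\mathcal X$. The same argument at a maximum gives
$$M\le\int_0^T\big|G(-\min\{m,Wt\})\big|\,dt=WT-1+\frac{\ln(1+W)}W\le W\Big(T-\frac3{6+4W}\Big).\tag{7}$$
Consequently
$$\Phi_c(W):=cW+\frac{0.8105}{T-3/(6+4W)}\le1.$$
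The function $\Phi_c$ is increasing, because $\Phi_c'>c-1/3$. Since $\Phi_{0.574}(0.58)>1.002$, we get $W<0.58$. Then $M<0.71$ by (7), and $z<0.653$.

With this bound on $z$, (6) allows $c=0.62$. Since $\Phi_{0.62}(0.53)>1.003$, we get $W<0.53$, and (7) gives $M<0.64$. ∎

## 3. Counting sign changes against a barrier

A **barrier** is a smooth periodic solution $y$, with $1+by>0$, of
$$y'(t)=-G(y(t-\sigma)),\qquad\sigma\ge\pi/2,\tag{8}$$
that has the following properties:

* its period exceeds $\sigma$;
* it has exactly two zeros per period, both simple;
* the curve $(y,y')$ is the boundary of a compact convex set $D$.

Let $[-m_y,M_y]$ be the range of $y$. By (8), $y$ has one increasing arc and one decreasing arc per period. Its maximum comes at time $\sigma$ after the upward zero, and its minimum at time $\sigma$ after the downward zero. So
$$D=\{(s,p):-m_y\le s\le M_y,\ -v_-(s)\le p\le v_+(s)\},$$
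where $v_\pm$ are concave and positive on $(-m_y,M_y)$, and
$$\int_0^{M_y}\frac{ds}{v_+(s)}=\int_{-m_y}^0\frac{ds}{v_-(s)}=\sigma.\tag{9}$$

For $-m_y<\xi<M_y$ put
$$A_\pm(\xi)=\int_0^\xi \frac{G(s)}{v_\pm(s)}\,ds\ge0.$$
Then
$$\big(M_y-A_+(\xi),\,-G(\xi)\big)\in D,\qquad\big(-m_y+A_-(\xi),\,-G(\xi)\big)\in D.\tag{10}$$
Indeed, let $y(t_0)=0$ and $y(t_1)=\xi$ on one increasing arc. Then $y'(t_1+\sigma)=-G(\xi)$, and
$$y(t_1+\sigma)=M_y-\int_{t_0}^{t_1}G(y(t))\,dt=M_y-A_+(\xi).$$
A decreasing arc gives the second point.

If $K\subset\operatorname{int}D$, then for each $x\in\mathcal X$ the difference $x-y$ has exactly one zero on each monotone arc of $y$, and that zero is simple. A point of $K\cap\partial D$ corresponds to a double zero. The next two lemmas exclude a first double zero, away from the extrema of $y$ and at them respectively.

**Lemma 5.** *Let $y$ be a barrier with $m<m_y$ and $M<M_y$. Then $K\subset\operatorname{int}D$.*

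*Proof.* For $\lambda\ge1$ let $D_\lambda=\{(s,\lambda p):(s,p)\in D\}$. Since $v_\pm>0$ on $[-m,M]$, there is a least $\lambda\ge1$ with $K\subset D_\lambda$. We show that $K\subset\operatorname{int}D_\lambda$. By compactness of $K$, this forces $\lambda=1$ and proves the lemma.

Take $x\in\mathcal X$. Put $\eta=x(-\tau)$ and $\xi=\psi(\eta)$, so that $x'(0)=-G(\xi)$. If $\eta=0$, then $(x(0),x'(0))=(x(0),0)$ is an interior point of $D_\lambda$.

Otherwise, let $(\alpha,\beta)$ be the largest interval containing $-\tau$ on which $x\ne0$. The solution $x$ tends to $0$ at both ends. At an infinite end this holds because $x$ is bounded and eventually monotone there.

We have $-\lambda v_-(x)\le x'\le\lambda v_+(x)$ at all times. If $\eta>0$, integrating (3) gives
$$M-x(0)\ge\int_\alpha^{-\tau}g(x)\,dt\ge\int_\alpha^{-\tau}\frac{g(x)\,x'}{\lambda v_+(x)}\,dt=\frac1\lambda\int_0^\eta\frac{g(s)}{v_+(s)}\,ds,$$
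$$x(0)+m\ge\int_{-\tau}^\beta g(x)\,dt\ge\int_{-\tau}^\beta\frac{-g(x)\,x'}{\lambda v_-(x)}\,dt=\frac1\lambda\int_0^\eta\frac{g(s)}{v_-(s)}\,ds.$$
If $\eta<0$, the same two final bounds follow by integrating $|g(x)|$ and exchanging the two time intervals.

By (4), concavity of $v_\pm$, and $v_\pm(0)>0$,
$$\psi'(s)\,v_\pm(s)\le\frac{\psi(s)}s\,v_\pm(s)\le v_\pm(\psi(s)).$$
Hence, for either sign of $\eta$,
$$\int_0^\eta\frac{g(s)}{v_\pm(s)}\,ds\ge\int_0^\eta\frac{G(\psi(s))\,\psi'(s)}{v_\pm(\psi(s))}\,ds=A_\pm(\xi).$$
This step does not require $\psi$ to be monotone. We conclude that
$$-m_y+\frac{A_-(\xi)}\lambda<x(0)<M_y-\frac{A_+(\xi)}\lambda.\tag{11}$$

Take convex combinations of the points (10), with weight $1/\lambda$, and the points $(M_y,0)$ and $(-m_y,0)$ respectively. This shows that both endpoints in (11), placed at height $-G(\xi)/\lambda$, belong to $D$.

So $(x(0),x'(0)/\lambda)$ is a relative interior point of a horizontal segment in $D$. A supporting line of $D$ at this point would have to be horizontal. But the height of the point lies strictly between the extreme heights $-G(M_y)$ and $-G(-m_y)$ of $D$. Hence the point lies in $\operatorname{int}D$, that is, $(x(0),x'(0))\in\operatorname{int}D_\lambda$. ∎

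**Lemma 6.** *Let $y$ be a barrier with $K\subset D$. Suppose that either $\sigma>\pi/2$, or $b=0$, $\sigma=\pi/2$ and $y=R\sin t$. Then $m<m_y$ and $M<M_y$.*

*Proof.* Suppose that $x(\tau)=M_y$ for some $x\in\mathcal X$. Then $x'(\tau)=0$, and so $x(0)=0$. Since $x'\le v_+(x)$, (9) shows that $x$ needs time at least $\sigma$ to go from $0$ to $M_y$. This is impossible if $\sigma>\tau$.

In the remaining case, $\sigma=\tau$ and $y=R\sin t$. Equality of the times forces $x'(0)=v_+(0)=R$. But $|x'(0)|=|g(x(-\tau))|<R$ by (M), since $|x|\le R$.

The minimum is treated in the same way. ∎

**Proposition 7.** *Consider a family of barriers of the kinds allowed in Lemma 6, indexed by a connected metric space, with $D$ varying continuously in the Hausdorff metric. If $m<m_y$ and $M<M_y$ for one member, then this holds for all members.*

*Proof.* The set of indices for which both inequalities hold is open. At a limit of such indices, Lemma 5 gives $K\subset D$, and Lemma 6 gives both strict inequalities. So the set is also closed. ∎

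If $b=0$, apply Proposition 7 to the barriers $R\sin t$, $R>0$. We get $M<R$ for every $R>0$, a contradiction. This proves Theorem 2 for $b=0$.

## 4. Barriers for the Möbius feedback

Now let $b=1$, so that $G(s)=s/(1+s)$.

**Proposition 8.** *For each $\rho_0\in(0,1/4)$ there is a connected continuous family of barriers, all with $\sigma>\pi/2$, such that:*

1. *one member satisfies $|G(y)|\le3\rho_0$;*
2. *one member satisfies $M_y>0.65$ and $G(-m_y)<-0.54$.*

This completes the proof of Theorem 2. By Lemma 4, the member in (2) has $M<M_y$ and $m<m_y$. By Proposition 7, so does the member in (1). Thus $G(M)<3\rho_0$ for all small $\rho_0$, which contradicts $M>0$.

The rest of this section proves Proposition 8. We write $O^*(c)$ for a complex number of modulus at most $c$.

### Step 1. The Fourier equations

Let $\rho\in[\rho_0,1/4]$ and $q=\rho^2\le1/16$. The unknowns are complex numbers $\zeta,a_2,a_3,\dots$, and we set $a_1=1$. Write
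$$1+q\zeta=\kappa e^{i\varepsilon},\qquad\gamma=\frac\pi2-\varepsilon,\qquad\kappa_k=\frac{i\kappa e^{-ik\gamma}}k=\frac{(-i)^{k-1}\kappa e^{ik\varepsilon}}k,$$
with $\kappa>0$. Note that $\kappa_1=1+q\zeta$. Define
$$U(\theta)=2\operatorname{Re}\sum_{k\ge1}\rho^ka_ke^{ik\theta},\qquad X(\theta)=2\operatorname{Re}\sum_{k\ge1}\kappa_k\rho^ka_ke^{ik\theta}.$$
Then
$$X'(\theta)=-\kappa\,U(\theta-\gamma).\tag{12}$$
The product $(1+X)(1-U)$ is constant if and only if
$$(\kappa_k-1)a_k=F_k+R_k\qquad(k\ge1),\tag{13}$$
where
$$F_k=\sum_{j=1}^{k-1}\kappa_ja_ja_{k-j},\qquad R_k=\sum_{j\ge1}q^j(\bar\kappa_j+\kappa_{k+j})\,\bar a_j\,a_{k+j}.$$
For $k=1$ this reads $\zeta=(\bar\kappa_1+\kappa_2)a_2+\widetilde R$, where $\widetilde R$ is the part of $R_1/q$ with $j\ge2$.

Let $Q$ be the set defined by
$$-0.9\le\operatorname{Re}\zeta\le-0.3,\qquad0\le\operatorname{Im}\zeta\le1.1,\qquad|a_k|\le B_k,$$
where
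$$B_1=1,\quad B_2=1.02,\quad B_3=1.03,\quad B_4=1.7,\quad B_k=\frac{3^{k-2}}k\quad(k\ge5).$$
The set $Q$ is convex, and it is compact for the norm $|\zeta|+\sup_k4^{-k}|a_k|$. Convergence in $Q$ is coordinatewise convergence. All the series above converge uniformly on $[\rho_0,1/4]\times Q$, and $U$ and $X$ are smooth.

Define a map by
$$a_k^*=\frac{F_k+R_k}{\kappa_k-1}\quad(k\ge2),\qquad\zeta^*=(\bar\kappa_1+\kappa_2)\,a_2^*+\widetilde R.\tag{14}$$
Its fixed points solve (13).

### Step 2. The map (14) sends $Q$ into $Q$

On $Q$ we have $\kappa^2\le1-0.6q+2.02q^2\le 1$. Hence
$$0.94375\le1-0.9q\le\operatorname{Re}\kappa_1\le\kappa\le1,\qquad0\le\varepsilon\le1.166\,q\le0.073.\tag{15}$$
We use the elementary relations
$$\big|1-\tfrac i2e^{i\phi}\big|^2=\tfrac54+\sin\phi,\qquad\big|1-\tfrac13e^{i\phi}\big|^2\le\tfrac49+\tfrac13\phi^2,\qquad|1-\kappa_2|^2=1+\tfrac14\kappa^2-\kappa\sin2\varepsilon.$$
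Together with $\operatorname{Re}\kappa_3\le-0.3$ and $\operatorname{Re}\kappa_4\le0$, they give
$$\begin{gathered}|\bar\kappa_1+\kappa_2|\le1.213,\qquad|\kappa_1+\kappa_2|\le1.151,\qquad|\kappa_1+\kappa_3|,\ |\bar\kappa_1+\kappa_3|\le0.69,\\ |1-\kappa_2|\ge1.04,\qquad|1-\kappa_3|\ge1.3,\qquad|1-\kappa_4|\ge1,\qquad|1-\kappa_k|\ge1-\tfrac1k.\end{gathered}\tag{16}$$

**The modes $k\le4$.** The $j$-th term of $R_k$ is at most
$$q^{j}\Big(\frac1j+\frac1{k+j}\Big)B_jB_{k+j}.$$
For $(k,j)=(2,1)$ we replace the bracket by $0.69$, using (16). From $j=5$ on, consecutive bounds have ratio less than $9/16$. So the sum over $j\ge5$ is at most $16/7$ times the fifth bound. Taking $q=1/16$ and rounding up gives:

| | $j=1$ | $j=2$ | $j=3$ | $j=4$ | $j\ge5$ | total |
|---|---|---|---|---|---|---|
| $\widetilde R$ | – | 0.0548 | 0.0040 | 0.0011 | 0.0010 | 0.061 |
| $R_2$ | 0.0445 | 0.0051 | 0.0008 | 0.0002 | 0.0002 | 0.051 |
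| $R_3$ | 0.1329 | 0.0151 | 0.0017 | 0.0004 | 0.0004 | 0.151 |
| $R_4$ | 0.4050 | 0.0359 | 0.0042 | 0.0009 | 0.0009 | 0.447 |

We have $F_2=\kappa_1$, $F_3=(\kappa_1+\kappa_2)a_2$, and $F_4=(\kappa_1+\kappa_3)a_3+\kappa_2a_2^2$. Therefore
$$|a_2^*|\le\frac{1.051}{1.04}<B_2,\qquad|a_3^*|\le\frac{1.151B_2+0.151}{1.3}<B_3,\qquad|a_4^*|\le0.69B_3+\frac{B_2^2}2+0.447<B_4.$$

**The modes $k\ge5$.** Here $B_{k+j}=3^j\frac k{k+j}B_k$ and $\big(\frac1j+\frac1{k+j}\big)\frac k{k+j}\le\frac1j$. So
$$|R_k|\le B_k\sum_{j\ge1}\Big(\frac3{16}\Big)^j\frac{B_j}j\le0.21B_k.$$
Also $|F_k|\le\sum_{j<k}B_jB_{k-j}/j$. For $k=5,6,7$ this sum is less than $3.01$, $8.14$, $20.63$. These are at most $0.56B_5$, $0.61B_6$, $0.60B_7$ respectively.

For $k\ge8$, pair $j$ with $k-j$ and use $B_j\le3^{j-2}/j$ for $j\ge4$:
$$\begin{aligned}\frac{|F_k|}{B_k}&\le\sum_{j=1}^3\frac{B_j}{j\,3^j}\Big(\frac k{k-j}\Big)^2+\frac1{18}\sum_{j=4}^{k-4}\Big(\frac1j+\frac1{k-j}\Big)^2\\&\le0.569+\frac29\sum_{j\ge4}\frac1{j^2}<0.64.\end{aligned}$$
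In every case $|F_k|+|R_k|\le(1-1/k)B_k$. Thus $|a_k^*|\le B_k$.

**The unknown $\zeta$.** The table and (16) give
$$a_2^*=-\frac{\kappa_1}{1-\kappa_2}+O^*(0.05),\qquad\zeta^*=-\kappa^2\,\frac{1-\frac i2e^{3i\varepsilon}}{1-\kappa_2}+O^*(0.122).\tag{17}$$
The tangent of $\arg(1-\kappa_2)$ is $\kappa\cos2\varepsilon/(2-\kappa\sin2\varepsilon)$. The tangent of $-\arg(1-\frac i2e^{i\phi})$ is $\cos\phi/(2+\sin\phi)$. So (15) yields, for $0\le\phi\le3\varepsilon$,
$$25^\circ\le\arg(1-\kappa_2)\le28.4^\circ,\qquad23.7^\circ\le-\arg\big(1-\tfrac i2e^{i\phi}\big)\le26.6^\circ.\tag{18}$$
The main term of $\zeta^*$ is therefore $-re^{-i\chi}$, with $0.89\le r\le1.17$ and $48.7^\circ\le\chi\le55^\circ$. Its real part lies in $[-0.773,-0.51]$ and its imaginary part in $[0.66,0.96]$. After adding the error $0.122$, $\zeta^*$ still lies in the required rectangle.

Thus (14) is a continuous map $[\rho_0,1/4]\times Q\to Q$. We use the following form of the Leray–Schauder continuation principle (see Browder [5]).

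> If $Q$ is a nonempty compact convex subset of a Banach space and $\mathcal T:[\rho_0,\rho_1]\times Q\to Q$ is continuous, then $\{(\rho,z):\mathcal T(\rho,z)=z\}$ has a connected subset that meets both $\rho=\rho_0$ and $\rho=\rho_1$.

Fix such a connected set, with $\rho_1=1/4$. We show that each of its points gives a barrier.

### Step 3. Information at a fixed point

The number $\kappa_1/(1-\kappa_2)$ has modulus at least $\kappa/\sqrt{1+\kappa^2/4}>0.85$. Its argument lies in $[-28.4^\circ,-20.8^\circ]$. By (17),
$$\operatorname{Re}a_2\le-0.69,\qquad\operatorname{Im}a_2\ge0.25,\qquad|a_2|\ge0.8,\qquad-32^\circ\le\arg(-a_2)\le0.\tag{19}$$

Next,
$$a_3=\frac{(\kappa_1+\kappa_2)(-a_2)}{1-\kappa_3}+O^*(0.12).$$
We have $0\le\arg(1-\kappa_3)\le4^\circ$ and, by (18), $-27^\circ\le\arg(\kappa_1+\kappa_2)\le0$. So the main term has argument in $[-63^\circ,0]$. Its modulus is at least $0.94\cdot0.8\cdot\frac34$, so its real part exceeds $0.25$. Hence
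$$\operatorname{Re}a_3>0.\tag{20}$$

Put $H_n=\sum_{k\ge n}B_k4^{1-k}$. Using $\sum_{k\ge1}(3/4)^k/k=\ln4$, we find
$$H_4\le0.087,\qquad H_3\le0.152,\qquad H_2\le0.407.$$
The harmonics of $U$ of order at least $n$ contribute at most $2\rho H_n$. In particular,
$$|U(\theta)-2\rho\cos\theta|\le2\rho\cdot0.407,\qquad|U|\le3\rho<1.\tag{21}$$

### Step 4. The periodic solution and its delay

Let $E=2\sum_{k\ge1}q^k|a_k|^2\operatorname{Re}\kappa_k$ be the mean of $XU$. Then $E\le2q(1+H_2^2)<1$. Since $\operatorname{Re}\kappa_2\ge0$,
$$E\ge2q\Big(0.94375-\frac{H_3^2}3\Big)\ge1.87\,q.$$
The functions $X$ and $U$ have mean zero, so (13) gives $(1+X)(1-U)=1-E$. Define
$$\nu=\frac{1-E}\kappa,\qquad\sigma=\frac\gamma\nu,\qquad y(t)=\frac{1+X(\nu t)}{1-E}-1.$$
Then $1+y(t)=1/(1-U(\nu t))>0$ and $G(y(t))=U(\nu t)$. By (12), $y$ solves the equation in (8). Its period $2\pi/\nu$ exceeds $\sigma$. By (15),
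$$\frac{2\sigma}\pi=\frac{(1-2\varepsilon/\pi)\,\kappa}{1-E}\ge\frac{(1-0.743q)(1-0.9q)}{1-1.87q}>1.$$

### Step 5. Zeros and convexity

Let $w=G(y)$. Write $w_j(t)=w(t-j\sigma)$ and $y_1=w_1/(1-w_1)$. From $w'=-(1-w)^2w_1$ we compute
$$w'^2-ww''=(1-w)^2(1-w_1)^2\,\Delta,\qquad\Delta=(1-w^2)\,y_1^2-ww_2.\tag{22}$$
We claim that $\Delta>0$ everywhere. This is clear where $ww_2<0$, so consider a time at which $ww_2\ge0$.

With $\phi=\nu t-\gamma$, we have $w=U(\phi+\gamma)$, $w_1=U(\phi)$ and $w_2=U(\phi-\gamma)$. The first harmonics of $w$ and $w_2$ are $-2\rho\sin(\phi-\varepsilon)$ and $2\rho\sin(\phi+\varepsilon)$. By (21), the condition $ww_2\ge0$ forces
$$\operatorname{dist}(\phi,\pi\mathbb Z)\le\arcsin0.407+\varepsilon<0.493.$$
So $\phi$ lies within $28.3^\circ$ of $0$ or of $\pi$, modulo $2\pi$, and $|\cos\phi|\ge0.88$.

* On the arc around $0$, we have $y_1\ge w_1\ge2\rho(0.88-0.407)>0.94\rho$.
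* On the arc around $\pi$, (19) gives $\operatorname{Re}(a_2e^{2i\phi})\le0$, because $32^\circ+56.6^\circ<90^\circ$. So $-w_1\ge2\rho(0.88-0.152)>1.45\rho$, and $-y_1\ge1.45\rho/(1+1.45\rho)>0.94\rho$.

In both cases $|y_1|\ge Y:=0.94\rho$. Next put
$$p=\frac{w+w_2}2=2\operatorname{Re}\sum_{k\ge1}\rho^ka_ke^{ik\phi}\cos k\gamma.$$
Since $|\cos\gamma|\le\varepsilon$ and $|\cos3\gamma|\le3\varepsilon$,
$$|p|\le2\rho\Big(0.073+\frac{B_2}4+0.219\,\frac{B_3}{16}+H_4\Big)\le0.86\rho.$$
Therefore
$$ww_2+Y^2w^2=2pw-(1-Y^2)w^2\le\frac{p^2}{1-Y^2}\le0.79\rho^2<Y^2.$$
This gives $\Delta\ge(1-w^2)Y^2-ww_2>0$, as claimed.

At a zero of $w$ we have $ww_2=0$, so $\phi$ lies in one of the two arcs. At such a zero $w'=-w_1$, which has a fixed strict sign on each arc. So each arc contains at most one zero. Since $U$ has mean zero, $w$ and $y$ have exactly two zeros per period, both simple.

The tangent vector of the curve $(y,y')$ is $-(w_1,w_1')$. By (22), it never vanishes and it rotates strictly monotonically. It is vertical exactly twice per period, so it turns through a total angle of $2\pi$. The curve therefore bounds a convex set $D$, and $y$ is a barrier.

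The set $D$ is the convex hull of the points $\big(U(\theta)/(1-U(\theta)),\,-U(\theta-\gamma)\big)$. Hence it depends continuously on $\rho$ and the fixed point.

### Step 6. The two ends of the family

At $\rho=\rho_0$, (21) gives assertion (1).

At $\rho=1/4$, (19) and (20) give
$$G(-m_y)\le U(\pi)\le-\frac12-\frac{0.69}8+\frac{H_4}2<-0.54.$$
Also
$$X(-\varepsilon)\ge\frac\kappa2+\frac{\kappa\operatorname{Im}a_2}{16}-\frac{H_3}6>0.46,$$
and so
$$1+M_y\ge\frac{1.46}{1-1.87/16}>1.65.$$
This is assertion (2). Proposition 8 is proved, and with it Theorems 1 and 2. ∎

## 5. Proof of Theorem 3

Let
$$u(s)=1+\frac{s^2}{1000}+s^4,\qquad\psi(x)=\int_0^x\frac{ds}{u(s)^2},\qquad g=\frac\psi{1+\psi}.$$
We have $|\psi|\le\int_0^\infty(1+s^4)^{-2}\,ds=3\pi/(8\sqrt2)<1$. So $g$ is bounded and real-analytic, with $g'>0$ and $Sg=S\psi=-2u''/u<0$. Moreover,
$$g(x)=x-x^2+Cx^3+O(x^4),\qquad C=1-\frac1{1500}.$$
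For $\mu>0$, the function $f=-2\mu g$ satisfies (H), and (2) becomes
$$x'(t)=-\sqrt3\,x(t)-2\mu\,g(x(t-h)),\qquad h=\frac{5\pi}6.\tag{23}$$

**Linear stability.** Put $P(\nu)=-\frac12(\sqrt3+i\nu)e^{i\nu h}$. The number $i\nu$ is a characteristic root at zero exactly when $P(\nu)=\mu$. Direct calculation gives
$$P(0)=-\frac{\sqrt3}2,\quad P(1)=1,\quad P(2)=\frac{-3\sqrt3+i}4,\quad P'(1)=\frac14+i\Big(\frac{\sqrt3}4+\frac{5\pi}6\Big).$$
For $\nu>1$ we have $|P(\nu)|>1$. For $0\le\nu<1$, the argument of $-P(\nu)$ lies in $[0,\pi)$, so $P(\nu)$ is not positive. Hence no root lies on the imaginary axis for $0\le\mu<1$. By continuation from $\mu=0$, the zero solution is exponentially stable for all such $\mu$.

At $\mu=1$ the only imaginary roots are $\pm i$. They are simple, and they cross transversally because $\operatorname{Im}P'(1)\ne0$.

**Direction of the bifurcation.** The Hopf bifurcation theorem [7, Chapter 11] gives a smooth branch of nonconstant periodic solutions $x(t)=Z(\nu t)$ of (23), where $Z$ is $2\pi$-periodic. It can be parametrized by the first Fourier coefficient $r>0$ of $Z$, so that $\mu,\nu=1+O(r^2)$ and
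$$Z(\theta)=2r\cos\theta+r^2\big(z_0+2\operatorname{Re}(z_2e^{2i\theta})\big)+O(r^3).$$
In Fourier coefficients, (23) reads $P(k\nu)\widehat Z_k=\mu\,\widehat{(g\circ Z)}_k$. The equations for $k=0$ and $k=2$ give
$$z_0=\frac2{1-P(0)}=8-4\sqrt3,\qquad z_2=\frac1{1-P(2)}=\frac4{4+3\sqrt3-i}.$$
The equation for $k=1$ gives
$$P'(1)(\nu-1)-(\mu-1)=Lr^2+o(r^2),\qquad L=3C-2z_0-2z_2.$$

Here $3C=2.998$, and $2z_0+2z_2$ has real part $3.00335\ldots$ and imaginary part $0.09349\ldots$. Thus $\operatorname{Re}L>-0.0054$ and $\operatorname{Im}L<-0.0934$. Also $0<\operatorname{Im}P'(1)<3.052$. Eliminating $\nu-1$, we obtain
$$\lim_{r\to0}\frac{\mu-1}{r^2}=\frac{\operatorname{Im}L}{4\operatorname{Im}P'(1)}-\operatorname{Re}L<-0.0076+0.0054<0.$$
So for small $r$ the periodic solutions occur at $\mu<1$, where the zero solution is exponentially stable. ∎

## References

1. I. Balázs, G. Röst, Hopf bifurcation for Wright-type delay differential equations: the simplest formula, period estimates, and the absence of folds, *Commun. Nonlinear Sci. Numer. Simul.* 84 (2020), 105188.
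2. B. Bánhelyi, T. Csendes, T. Krisztin, A. Neumaier, Global attractivity of the zero solution for Wright's equation, *SIAM J. Appl. Dyn. Syst.* 13 (2014), 537–563.
3. F. A. Bartha, Á. Garab, T. Krisztin, Morse decomposition of scalar differential equations with state-dependent delay, arXiv:2410.23491.
4. J. B. van den Berg, J. Jaquette, A proof of Wright's conjecture, *J. Differential Equations* 264 (2018), 7412–7462.
5. F. E. Browder, On continuity of fixed points under deformations of continuous mappings, *Summa Brasil. Math.* 4 (1960), 183–191.
6. M. Díaz, K. Hasík, J. Kopfová, S. Trofimchuk, Global stability of Wright-type equations with negative Schwarzian, arXiv:2502.15965.
7. J. K. Hale, S. M. Verduyn Lunel, *Introduction to Functional Differential Equations*, Springer, 1993.
8. V. Jiménez López, E. Parreño, L.A.S. and negative Schwarzian derivative do not imply G.A.S. in Clark's equation, *J. Dynam. Differential Equations* 28 (2016), 339–374.
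9. J. L. Kaplan, J. A. Yorke, On the stability of a periodic solution of a differential delay equation, *SIAM J. Math. Anal.* 6 (1975), 268–282.
10. T. Krisztin, Periodic orbits and the global attractor for delayed monotone negative feedback, *Electron. J. Qual. Theory Differ. Equ.*, Proc. 6th Colloq. QTDE (2000).
11. E. Liz, M. Pinto, G. Robledo, S. Trofimchuk, V. Tkachenko, Wright type delay differential equations with negative Schwarzian, *Discrete Contin. Dyn. Syst.* 9 (2003), 309–321.
12. E. Liz, V. Tkachenko, S. Trofimchuk, A global stability criterion for scalar functional differential equations, *SIAM J. Math. Anal.* 35 (2003), 596–622.
13. J. Mallet-Paret, Morse decompositions for delay-differential equations, *J. Differential Equations* 72 (1988), 270–315.
14. J. Mallet-Paret, G. R. Sell, Systems of differential delay equations: Floquet multipliers and discrete Lyapunov functions, *J. Differential Equations* 125 (1996), 385–440.
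15. H.-O. Walther, A theorem on the amplitudes of periodic solutions of differential delay equations with applications to bifurcation, *J. Differential Equations* 29 (1978), 396–404.
16. E. M. Wright, A non-linear difference-differential equation, *J. Reine Angew. Math.* 194 (1955), 66–87.
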